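\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Mrow}{\calM^{\mathrm{row}}}
\newcommand{\Mcol}{\calM^{\mathrm{col}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\les}{\lessapprox}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\title{Sharp exponents in weighted estimates on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

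\begin{abstract}
We determine, up to a logarithmic factor, the best constant in the estimate $L^p(w_1)\times L^q(w_2)\to L^r(w_1^{r/p}w_2^{r/q})$ for bilinear bi-parameter Calder\'on--Zygmund operators in the whole range $1/2<r\le 1$. It is $[w_1]_{A_p}^{1/(p-1)}[w_2]_{A_q}^{1/(q-1)}$. The logarithm cannot be dropped altogether, and for every $r>1$ this bound fails by a power. The proof also gives the optimal exponent $1/(p-1)$ for the bi-parameter strong maximal function, and places the optimal exponent of the linear bi-parameter $A_2$ problem between $5/4$ and $3/2$.
\end{abstract}

\maketitle

\section{Introduction}
A Calder\'on--Zygmund operator (CZO) is bounded on $L^p(w)$ for every Muckenhoupt weight $w$. In the one-parameter theory it is also known how the norm grows with the weight. See Buckley \cite{Bu} for the maximal function, Hyt\"onen \cite{Hy} for linear CZOs and Li--Moen--Sun \cite{LMS} for multilinear ones. Such bounds are now usually derived from sparse domination.

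A bi-parameter kernel on $\R^n\times\R^m$ is singular whenever $x_1=y_1$ or $x_2=y_2$, and the weights are tested on rectangles. Here sparse domination fails \cite{BCOR,Hu}, but the qualitative theory is well understood. Airta, Li, Martikainen and Vuorinen \cite{ALMV}, completing \cite{LMV}, proved that every bilinear bi-parameter CZO maps $L^p(w_1)\times L^q(w_2)$ to $L^r(w_1^{r/p}w_2^{r/q})$ with some constant $C([w_1]_{A_p},[w_2]_{A_q})$. Li, Martikainen and Vuorinen \cite{LMV2} later extended this to the larger class of genuinely multilinear weights. Neither work identifies the constant. Our main result does so for the theorem of \cite{ALMV} when $r\le1$.

\begin{thm}\label{thm:main}
Let $T$ be a bilinear bi-parameter CZO in the sense of \cite{LMV}. Suppose $1<p,q<\infty$ and $1/r=1/p+1/q$, let $w_1\in A_p$ and $w_2\in A_q$ be bi-parameter weights, and put $w=w_1^{r/p}w_2^{r/q}$. If $r\le 1$, then
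\[
\|T(f,g)\|_{L^r(w)}\le C[w_1]_{A_p}^{\frac1{p-1}}[w_2]_{A_q}^{\frac1{q-1}}\log^C\big(e[w_1]_{A_p}[w_2]_{A_q}\big)\|f\|_{L^p(w_1)}\|g\|_{L^q(w_2)}.
\]
If $r>1$, the same holds with the exponents $\frac r{p-r}$ and $\frac r{q-r}$. The constant $C$ depends only on $n,m,p,q$ and the CZO constants of $T$.
\end{thm}

Thus for $r\le1$ the second parameter costs only a logarithm. Neither the exponents nor the range of this bound can be improved.

\begin{thm}\label{thm:lower}
Let $\|T\|$ denote the norm in Theorem \ref{thm:main}.
\begin{enumerate}
\item There is a CZO $T$ such that for all $K_1,K_2\ge1$ some weights with $[w_1]_{A_p}\sim K_1$, $[w_2]_{A_q}\sim K_2$ give $\|T\|\gtrsim K_1^{1/(p-1)}K_2^{1/(q-1)}$.
\item If $n=m=1$ and $p=q=2$, the same $T$ has $\|T\|\gtrsim[w]_{A_2}^2\log[w]_{A_2}$ for weights $w_1=w_2=w$ of arbitrarily large characteristic.
\item Let $n=m=1$, $r>1$ and $\kappa=(\min(p,q)-1)/(2r')$. For all large $Q$ there are a CZO with constants $\lesssim1$ and weights with $[w_1]_{A_p}\lesssim Q^{p-1}$, $[w_2]_{A_q}\lesssim Q^{q-1}$ such that $\|T\|\gtrsim Q^{2+\kappa}$.
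\end{enumerate}
\end{thm}

The case $r<1$ of Theorem \ref{thm:main} needs the optimal exponent for the strong maximal function $M$. Iteration gives the exponent $2/(p-1)$, and Luque--P\'erez--Rela \cite{LPR} asked whether Buckley's bound holds. Lerner \cite{Le} showed that on $L^2(w)$ the norm can be as large as $[w]_{A_2}(\log[w]_{A_2})^{1/2}$. Ombrosi and Rey \cite{OR} lowered the upper exponent to $\frac2{p-1}-\frac1{2p(p-1)}$, which is $7/4$ for $p=2$. We close the gap between the exponents.

\begin{thm}\label{thm:max}
For $1<p<\infty$ and every bi-parameter weight $w\in A_p$ we have
\[
\|Mf\|_{L^p(w)}\le C[w]_{A_p}^{\frac1{p-1}}\log^C(e[w]_{A_p})\|f\|_{L^p(w)}.
\]
\end{thm}

For linear bi-parameter CZOs, Di Plinio, Wick and Williams \cite{DWW}, improving on Barron--Pipher \cite{BP}, obtained the exponent $\max(3,2p')$. For paraproduct free operators they have $3$ when $p=2$ and $2$ when $p\ge3$. The last exponent is described there as sharp. It is indeed attained by tensor products if $w$ is measured by the largest $A_p$ constant of its slices. For the rectangular characteristic used here, more is true.

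\begin{thm}\label{thm:lin}
A linear bi-parameter CZO in the sense of \cite{Ma} satisfies
\[
\|Tf\|_{L^p(w)}\le C[w]_{A_p}^{1+\frac1{p(p-1)}}\log^C(e[w]_{A_p})\|f\|_{L^p(w)},\qquad 1<p<\infty.
\]
For $p=2$ and $n=m=1$ the exponent $3/2$ cannot be replaced, uniformly over CZOs with bounded constants, by any number below $5/4$.
\end{thm}

We do not determine the best power of the logarithm, the optimal exponents for $r>1$, or the optimal exponent in Theorem \ref{thm:lin}. We treat two parameters only, and we do not quantify the larger weight class of \cite{LMV2}.

\subsection{In-depth discussion}
The proof has three ingredients. The first is a Carleson embedding theorem that is almost linear in the $A_\infty$ constant (Section \ref{sec:emb}). It uses the selection of C\'ordoba--Fefferman \cite{CF} and the fact that the product of a horizontal and a vertical oscillation of the weight is controlled by a single $A_\infty$ constant. The hyperbolic count in \cite{Le} and the sparse intersections in \cite{OR} reflect the same fact.

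The second is a substitute for sparse domination (Proposition \ref{prop:dom}). Its error terms pair a horizontal oscillation of one function with a vertical oscillation of another. They can be moved from one function to the other by Proposition \ref{prop:transfer}, a summation by parts in the spirit of Brossard \cite{Br} and Merryfield \cite{Me}. This lets us charge all cancellation to the two inputs, so that the output weight costs nothing.

The third is a fractional covering lemma for the level sets of $M$ (Lemma \ref{lem:cover}). It gives Theorem \ref{thm:max}, which allows us to extrapolate from $r=1$ with only a logarithmic loss.

\section{Notations and preliminaries}\label{sec:def}
\subsection*{Basic notation}
Constants in $\lesssim$ and $\sim$, and those denoted by $c$ and $C$, depend only on the dimensions, the exponents and the CZO constants. A rectangle is a product $R=I\times J$ of cubes $I\subset\R^n$, $J\subset\R^m$. We write $\av f_R=|R|^{-1}\int_Rf$ and $\av f_R^\sigma=\av{f\sigma}_R/\av\sigma_R$, and $Mf=\sup_R\av{|f|}_R1_R$. The $k$th dyadic parent of $I$ is $I^{(k)}$, $h_I$ is a cancellative Haar function, and $h_I^0=|I|^{-1/2}1_I$.

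In dyadic arguments $\calD$ is the finite collection of all dyadic subrectangles of some $R_0$ down to some small scale, and all functions live on $R_0$. No bound depends on these choices. The rectangles with a given $I$ form a \emph{row}, and those with a given $J$ form a \emph{column}. The maximal function over $\calD$ is $M_\calD$.

\subsection*{Weights}
We set
\[
[w]_{A_p}=\sup_R\av w_R\av{w^{1-p'}}_R^{p-1},\qquad
[\sigma]_{A_\infty}=\sup_R\frac1{\sigma(R)}\int_RM(\sigma1_R).
\]
Jensen's inequality gives $\av\sigma_R\le[\sigma]_{A_t}\av{\sigma^{1/2}}_R^2$, so that $[\sigma]_{A_\infty}\lesssim[\sigma]_{A_t}$. In particular $[w^{1-p'}]_{A_\infty}\lesssim[w]_{A_p}^{1/(p-1)}$.

Throughout, $k\ge1$ is an integer exceeding the complexity of the model operator at hand. We let $L$ be the sum of $k$, the logarithms of the characteristics of the given weights, and a large constant. We write
\[
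A\les B\quad\text{for}\quad A\le L^CB.
\]
Fix $s$ larger than $p,q,p',q'$. Let $\calA$ be the class of weights whose $A_s$ characteristic over the dyadic subrectangles of $R_0$ is at most $e^{CL}$. Up to a change of $C$, it is closed under minima, geometric means and passing to comparable weights. For $u\in\calA$ the following facts are immediate from the $A_s$ condition.
\begin{itemize}
\item[(A1)] If $R'\subset R$ are at most $k$ generations apart in each variable, then $|\log\av u_{R'}-\log\av u_R|\lesssim L$.
\item[(A2)] $|\log u-\log\av u_R|\lesssim L$ on all but one per cent of $R$.
\item[(A3)] $\av{u^{-\eta}}_R\sim\av u_R^{-\eta}$ for $0\le\eta\le1/L$.
\end{itemize}

\subsection*{Maximal functionals}
For a non-negative sequence $\Theta=(\Theta_R)_{R\in\calD}$ let
\[
\Sigma(\Theta)=\sum_R\Theta_R|R|,\qquad \calM(\Theta)=\int\sup_R\Theta_R1_R.
\]
Let $\Mrow(\Theta)$ be the sum over all rows of $\calM$ applied to the restriction of $\Theta$ to the row, and define $\Mcol$ likewise. We write $\av u$ for the sequence $(\av u_R)_R$.

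A sequence $(c_J)$ is \emph{$A$-Carleson} if $\sum_{J\subset J_0}c_J|J|\le A|J_0|$ for all $J_0$. If $c$ is $A$-Carleson in every row, then $\Sigma(c\Theta)\le A\Mrow(\Theta)$. Conversely, $\Mrow(\Theta)=\Sigma(c\Theta)$ for some $c$ that is $1$-Carleson in every row.

\subsection*{Singular integrals}
We use CZOs only through the representation theorem \cite[Theorem 1.3]{LMV}. It expresses $\av{T(f_1,f_2),f_3}$ as an average, over dyadic grids, of a sum of model forms $\Lambda(f_1,f_2,f_3)$ whose coefficients decay exponentially in the complexity. Up to interchanging the variables, there are three kinds:
\begin{gather*}
\sum_{R=I\times J}\ \sum_{I_i^{(k_i)}=I,\ J_i^{(l_i)}=J}a_{R,(I_i),(J_i)}\frac{\prod_i|I_i\times J_i|^{1/2}}{|R|^2}\prod_{i=1}^3\av{f_i,\tilde h_{I_i}\otimes\tilde h_{J_i}},\\
\sum_{I}\sum_{I_i^{(k_i)}=I}\frac{\prod_i|I_i|^{1/2}}{|I|^2}\sum_Ja_{(I_i),J}\prod_{i=1}^3\av{f_i,\tilde h_{I_i}\otimes e_{i,J}},\qquad
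\sum_{R=I\times J}a_R\prod_{i=1}^3\av{f_i,e_{i,I}\otimes e_{i,J}}.
\end{gather*}
These are the shifts, partial paraproducts and full paraproducts. In each variable $\tilde h=h$ for two fixed indices $i$, and $\tilde h\in\{h,h^0\}$ for the third. Also $e_{i,J}=h_J$ for one fixed $i$, and $e_{i,J}=1_J/|J|$ for the others. The coefficients satisfy, respectively, $|a|\le1$, $\sum_{J\subset J_0}|a_{(I_i),J}|^2\le|J_0|$, and $\sum_{R\subset\Omega}|a_R|^2\le|\Omega|$ for open sets $\Omega$.

The linear representation \cite{Ma} (see also \cite{HPW}) consists of the forms $\Lambda(f_1,1,f_3)$ with a non-cancellative second slot. It suffices to bound finite sums. These split into parts living on disjoint rectangles $R_0$, and we take $\calD$ so deep that all Haar functions involved are constant on its minimal rectangles.

\section{A Carleson embedding theorem}\label{sec:emb}
In this section $Q=[\sigma]_{A_\infty}$.

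\begin{thm}\label{thm:emb}
For $0<\delta\le1$ and $F\ge0$ we have
\[
\calM\big((\av F^\sigma)^{1+\delta}\av\sigma\big)\lesssim\delta^{-7}Q\log(eQ)\int F^{1+\delta}\sigma.
\]
\end{thm}

For $x\in R=I\times J$ define
\[
a_R(x)=1+\log\sup_{x_1\in I'\subset I}\frac{\av\sigma_{I'\times J}}{\av\sigma_R},\qquad
b_R(x)=1+\log\sup_{x_2\in J'\subset J}\frac{\av\sigma_{I\times J'}}{\av\sigma_R}.
\]

\begin{lem}\label{lem:ab}
For $t=1,2,\dots$ we have $\int_R(a_Rb_R)^t\sigma\le(Ct^2Q)^t\sigma(R)$.
\end{lem}
\begin{proof}
Let $A_0=I$, and let $A_i$ be the union of the maximal $I'\subset I$ with $\av\sigma_{I'\times J}>2^{(n+1)i}\av\sigma_R$. Then $A_{i+1}$ covers at most half of each maximal cube $I'$ of $A_i$. Define $B_j\subset J$ symmetrically. The sets $(I'\setminus A_{i+1})\times(J'\setminus B_{j+1})$ are pairwise disjoint and fill at least a quarter of $I'\times J'$. Applying the definition of $Q$ to each maximal rectangle of $A_i\times B_j$ gives
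\[
\sum_{i'\ge i,\,j'\ge j}\sigma(A_{i'}\times B_{j'})\le4Q\,\sigma(A_i\times B_j).
\]
Let $i(x)$ and $j(x)$ be the largest indices with $x\in A_i\times B_j$. Iterating $t$ times, we get $\int_R\binom{i(x)+t}t\binom{j(x)+t}t\sigma\le(4Q)^t\sigma(R)$. It remains to note that $a_R\lesssim1+i$, $b_R\lesssim1+j$ and $\binom{i+t}t\ge((1+i)/t)^t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:emb}]
Fix a set $E$ and $0<\lambda<1$. Put $\ell=\log(e/\lambda)$ and $\calR=\{R\colon\lambda<\av{1_E}_R^\sigma\le2\lambda\}$. We first show that
\begin{equation}\label{eq:restr}
\calM(\av\sigma1_\calR)\lesssim\ell^4\lambda^{-1}Q\log(eQ)\sigma(E).
\end{equation}
Splitting $\calR$ in two and using symmetry, we may assume that for every $R\in\calR$ we have $a_R\le b_R$ on a subset of $E\cap R$ of $\sigma$-measure at least $\lambda\sigma(R)/2$.

Say that $R$ has \emph{level} $t$ if $2^t<\av\sigma_R\le2^{t+1}$. List the members of $\calR$ of level $t$ by decreasing $|J|$, breaking ties by decreasing $|I|$. Select a rectangle if those of level $t$ already selected cover at most half of it. Let $\calS$ be the selected rectangles of all levels. The $L^2$ bound of $M$ gives $\calM(\av\sigma1_\calR)\lesssim\sum_{R\in\calS}\sigma(R)$. Moreover, for every $R$,
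\begin{equation}\label{eq:box}
\sum_{R'\in\calS,\,R'\subset R}\sigma(R')\lesssim\sum_t2^t|R\cap\{M(\sigma1_R)>2^t\}|\lesssim Q\sigma(R).
\end{equation}

For $x\in R\in\calS$ let $N_R(x)$ count the rectangles of the same level that contain $x$ and were selected before $R$. They have the form $I'\times J'$ with $I'\subsetneq I$ and $J'\supset J$. Of two such rectangles with $I''\subsetneq I'$, the one with side $I''$ was selected first. Hence the cubes $I''\subsetneq I'$ cover at most half of $I'$. So $\{N_R\ge N\}$ is a union of rectangles $I'\times J$ of total measure at most $2^{-N}|R|$, and
\begin{equation}\label{eq:NR}
\sigma(\{N_R=N,\ a_R\le A\})\le e^A2^{-N}\sigma(R).
\end{equation}

Let $G_R$ consist of those $x\in E\cap R$ for which $a_R(x)\le b_R(x)$ and
\begin{enumerate}
\item $a_R(x)b_R(x)\le C\ell^2Q$;
\item $\av\sigma_{R'}\ge\lambda\av\sigma_R/100$ whenever $x\in R'\subset R$ and $R'$ shares a side with $R$;
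\item $N_R(x)\le2a_R(x)+C\ell$;
\item at most $CQ$ rectangles $R'\in\calS$ satisfy $x\in R'\subset R$.
\end{enumerate}
Each condition removes from $E\cap R$ a set of $\sigma$-measure at most $\lambda\sigma(R)/20$. For (1) use Lemma \ref{lem:ab} with $t\sim\ell$. For (2) sum over the maximal offending rectangles, and for (3) sum \eqref{eq:NR} over $N$. For (4) use \eqref{eq:box} and $\sigma(E\cap R')\le2\lambda\sigma(R')$. Thus $\sigma(G_R)\ge\lambda\sigma(R)/4$.

Fix $x$ and $A=2^i\geq 1$, and consider the $R\in\calS$ with $x\in G_R$ and $A\le a_R(x)<2A$. They satisfy $A\le a_R(x)\le b_R(x)\le B:=C\ell^2Q/A$. Choose one that is maximal under inclusion, say $R$. By (4) it contains at most $CQ$ of the others. Any remaining $R'$ crosses $R$, so $R\cap R'$ shares a side with both. By (2) and the definition of $a$ and $b$, the levels of $R$ and $R'$ differ by $O(B+\ell)$. Each level contributes $O(A+\ell)$ rectangles, by (3) applied to the one selected last. The total is $\lesssim Q+(A+\ell)(B+\ell)\lesssim\ell^3Q$. There are $O(\ell\log(eQ))$ values of $A$. Hence $\sum_\calS1_{G_R}\lesssim\ell^4Q\log(eQ)1_E$, and \eqref{eq:restr} follows.

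By a geometric sum, \eqref{eq:restr} also holds for $\calR=\{\av{1_E}^\sigma>\lambda\}$. If $\av F_R^\sigma>2^t$, then $\av{1_{\{F>2^{t+i-1}\}}}_R^\sigma>c2^{-i}(1+i)^{-2}$ for some $i\ge0$. The quantity to be estimated is therefore at most a constant times
\[
Q\log(eQ)\sum_{i\ge0}2^i(1+i)^6\sum_t2^{t(1+\delta)}\sigma(\{F>2^{t+i-1}\})\lesssim\delta^{-7}Q\log(eQ)\int F^{1+\delta}\sigma.\qedhere
\]
\end{proof}

\section{Oscillation of weights}\label{sec:osc}
Let $u\in\calA$. In the following definitions $u$ is replaced by its averages over the minimal rectangles of $\calD$, so that nothing changes below the bottom scale. For $R=I\times J$ put
\[
\alpha_R=\Big(\frac{\av u_{I'\times J}}{\av u_R}-1\Big)_{I'^{(k)}=I},\qquad
\beta_R(u)=\max_{J'^{(1)}=J}\Big|\frac{\av u_{I\times J'}}{\av u_R}-1\Big|.
\]
We measure $\alpha_R$ by the $L^\rho$ norm $\|\cdot\|$ of the uniform probability on the cubes $I'$, where $\rho=1+1/k$. This norm is comparable to the $L^1$ norm, uniformly in $k$.

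Let $J=J_0\supset J_1\supset\cdots$ be a random chain of successive dyadic children, in which $J_l$ has probability $u(I\times J_l)/u(R)$. Then $\alpha_l:=\alpha_{I\times J_l}$ is a martingale. Define
\[
H_R(u)=\E\|\alpha_k\|^2,\qquad D_R(u)=H_R(u)-\|\alpha_0\|^2\ge0.
\]
For $l\le k$ we have
\begin{equation}\label{eq:conv}
\E(\|\alpha_l\|-\|\alpha_0\|)^2\le D_R,\qquad \E\|\alpha_l-\alpha_0\|^2\lesssim kD_R.
\end{equation}
The first bound holds because $\|\alpha_l\|$ is a submartingale. The second holds because $\|\cdot\|^2$ is strongly convex with modulus $\rho-1$, see \cite{BCL}. A star indicates that the two variables have been interchanged. Notice that $\beta(u)^2\lesssim\|\alpha^*\|^2\le H^*(u)$.

The next lemma is a variant of a one-parameter estimate of Fefferman, Kenig and Pipher \cite{FKP}.

\begin{lem}\label{lem:1D}
$H(u)$ is $L^C$-Carleson in every column, and $H^*(u)$ is $L^C$-Carleson in every row.
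\end{lem}
\begin{proof}
Let $U$ be a weight on $\R^n$, with martingale differences $\Delta_{I'}U$. For $t>0$,
\begin{equation}\label{eq:level}
\sum_{I'\subset I_0,\ t<\av U_{I'}\le2t}\frac{\|\Delta_{I'}U\|_2^2}{\av U_{I'}}\lesssim U(I_0).
\end{equation}
Indeed, telescope $\varphi(\av U_{I'})|I'|$, where $\varphi$ is the convex $C^1$ function that equals $y^2/t$ for $y\le2^{n+1}t$ and is affine afterwards.

Fix $J$, and for $J'^{(k)}=J$ let $U_{J'}(x_1)=\av{u(x_1,\cdot)}_{J'}$. Expanding $\alpha_{I\times J'}$ in martingale differences and using Cauchy--Schwarz gives
\[
H_{I\times J}\,u(I\times J)\lesssim k\sum_{J'}|J'|\sum_{l<k}\sum_{I'^{(l)}=I}\frac{\|\Delta_{I'}U_{J'}\|_2^2}{\av{U_{J'}}_{I'}}.
\]
Inside a given cube $I_*$, consider the $I$ with $2^t<\av u_{I\times J}\le2^{t+1}$, and let $I_0$ be a maximal one. By (A1) the denominators above lie in $O(L)$ dyadic intervals. So \eqref{eq:level} shows that the sum of $H_{I\times J}|I|$ over these $I\subset I_0$ is $\les|I_0|$. By (A2) we have $|\log_2u-t|\lesssim L$ on most of $I_0\times J$. Hence the cubes $I_0$, for all $t$ together, have total measure $\lesssim L|I_*|$.
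\end{proof}

\begin{prop}\label{prop:transfer}
Let $u$ and a bounded number of weights $v_i$ belong to $\calA$, and let $-1/L\le\theta_i\lesssim1$. Put
\[
\Phi=\prod_i\av{v_i}^{\theta_i},\qquad\Theta=\av u\Phi,\qquad b^2=\sum_i|\theta_i|\beta(v_i)^2.
\]
Then, with $H=H(u)$ and $D=D(u)$,
\[
X:=\Mrow(H\Theta)+\Sigma(D\Theta)\les\calM(\Theta)+\Sigma(Hb^2\Theta).
\]
\end{prop}
\begin{proof}
Write $\beta=\beta(u)$. At a rectangle $R=I\times J$ let $\phi=\Phi_{I\times J_1}/\Phi_R-1$. The ratios $\av{v_i}_{I\times J_1}/\av{v_i}_R$ lie in $[e^{-CL},2^m]$ and have mean one with respect to Lebesgue measure. Taylor's formula therefore gives
\begin{equation}\label{eq:phi}
|\phi|\lesssim\min(1,Lb),\qquad|\E\phi|\lesssim L^2(b^2+b\beta).
\end{equation}

\textbf{Step 1: the sum of $D$.} Let $Y_R=\sum_{l<k}\E\|\alpha_l\|^2$. Then $\E Y_{I\times J_1}-Y_R=D_R$. Also $\E|Y_{I\times J_1}-k\|\alpha_0\|^2|\le2k(D_RH_R)^{1/2}$ by \eqref{eq:conv}. Together with \eqref{eq:phi} this gives
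\[
\E[Y_{I\times J_1}(1+\phi)]-Y_R\ge\tfrac12D_R-L^CH_R(b^2+b\beta).
\]
Multiply by $u(R)\Phi_R$ and sum over each row. The left side telescopes to at most $k\sum H_R\Theta_R|R|$, summed over the $R$ with $J$ minimal. These columns are disjoint, so by Lemma \ref{lem:1D} this is $\les\calM(\Theta)$. Thus
\begin{equation}\label{eq:step1}
\Sigma(D\Theta)\les\calM(\Theta)+\Sigma(H(b^2+b\beta)\Theta).
\end{equation}

\textbf{Step 2: oscillation that persists.} The factorisation algorithm of \cite{CJR}, run with the dyadic strong maximal function, gives $u=u_+u_-^{1-s}$ with $\av{u_\pm}_R\le e^{CL}\inf_Ru_\pm$. Let $\tau(R)=\log(\inf_Ru_+\inf_Ru_-)$, using essential infima. Then $\tau$ increases as $R$ shrinks, and
\begin{equation}\label{eq:clock}
|\log\av u_{R'}-\log\av u_R|\lesssim L+\tau(R')-\tau(R),\qquad R'\subset R.
\end{equation}
Fix $K=CL$ so large that, in any partition of $R$ into rectangles $R'$, those with $\tau(R')>\tau(R)+K$ cover at most a tenth of $R$. Define
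\[
\underline\alpha_R=\min\{\|\alpha_{I\times J'}\|\colon J'\supset J,\ \tau(I\times J')\ge\tau(R)-4K\}.
\]
Let $c$ be $1$-Carleson in every row. We claim that
\begin{equation}\label{eq:step2}
\Sigma(c\,\underline\alpha^2\Theta)\les\calM(\Theta).
\end{equation}
For $R=I\times J$ let $\hat J\supset J$ be the largest cube with $\tau(I\times\hat J)\ge\tau(R)-3K$. Let $I_x\times J_x$ be the minimal rectangle containing $x$. Let $G_R$ be the set of $x\in R$ such that
\begin{gather*}
\tau(I_x\times J_x)\le\tau(R)+K,\qquad\tau(I_x\times\hat J^{(1)})\le\tau(I\times\hat J^{(1)})+K,\\
\sum_{x_1\in I'\subset I}\|\alpha_{I'\times\hat J}\|^2\le L^C,\qquad\sum_{x_2\in J'\subset J}c_{I\times J'}\le10.
\end{gather*}
The second condition is omitted if $\hat J$ is the top cube. By Lemma \ref{lem:1D} and Chebyshev's inequality, $|G_R|\ge|R|/2$.

Fix $x$, and among the $R$ with $x\in G_R$ choose one with the largest $I$. Suppose that also $x\in G_{R'}$, where $R'=I'\times J'$. The first condition gives $|\tau(R')-\tau(R)|\le K$. If $J'\supset\hat J^{(1)}$, the second would give $\tau(R')\le\tau(I_x\times\hat J^{(1)})<\tau(R)-2K$. Hence $J'\subset\hat J$. Moreover $\tau(I'\times\hat J)\ge\tau(R)-3K\ge\tau(R')-4K$, so $\underline\alpha_{R'}\le\|\alpha_{I'\times\hat J}\|$. The last two conditions now give $\sum_{R'}c_{R'}\underline\alpha_{R'}^21_{G_{R'}}(x)\les1$, and \eqref{eq:step2} follows.

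\textbf{Step 3: oscillation that is new.} We claim that
\begin{equation}\label{eq:step3}
\Sigma(c(\|\alpha\|-\underline\alpha)^2\Theta)\les\Sigma((D+Hb^2)\Theta).
\end{equation}
Fix a row, and drop $I$ from the notation. Fix an integer $g$ and a maximal $J_*$ with $\tau(J_*)\ge gK$. Let $\calT=\{J\subset J_*\colon\tau(J)<(g+5)K\}$, and put
\[
\mu_J=\min_{J\subset J'\subset J_*}\|\alpha_{J'}\|,\qquad\psi_J=(\|\alpha_J\|-\mu_J)^2.
\]
Every $J$ lies in at most five such trees. In the one with $\tau(J)\ge(g+4)K$ we have $\mu_J\le\underline\alpha_J$. So it suffices to prove
\begin{equation}\label{eq:tree}
\sum_{J\in\calT}c_J\psi_J\Theta_J|J|\les\sum_{J\in\calT}(D_J+\psi_Jb_J^2)\Theta_J|J|.
\end{equation}

Let $\eta=1/L$ and
\[
Z_J=1+\frac1{|J|}\sum_{J'\subset J}c_{J'}|J'|\in[1,2],\qquad N_J=\Big(\frac{\av u_J}{\av u_{J_*}}\Big)^{-\eta}Z_J^{\eta/2}.
\]
By \eqref{eq:clock}, $N\sim1$ on $\calT$. Put $t=\av u_{J_1}/\av u_J$ and $z=Z_{J_1}/Z_J$. Their Lebesgue means are $1$ and $1-c_J/Z_J$, and $\E N_{J_1}/N_J$ is the Lebesgue mean of $t^{1-\eta}z^{\eta/2}$. The AM--GM inequality gives
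\[
t^{1-\eta}z^{\eta/2}\le(1-\eta)t+\eta\sqrt z-\eta(\sqrt t-z^{1/4})^2,\qquad \sqrt z=\tfrac12(1+z)-\tfrac12(\sqrt z-1)^2.
\]
With $\xi^2=c_J+\beta_J^2+\max|z-1|^2$ we conclude that $\E N_{J_1}/N_J\le1-\xi^2/(CL)$. Also $|N_{J_1}/N_J-1|\lesssim\xi$. By \eqref{eq:phi}, the relative increment $\phi'=(\Phi N)_{J_1}/(\Phi N)_J-1$ thus satisfies
\[
|\phi'|\lesssim\min(1,Lb+\xi),\qquad\E\phi'\le-\frac{\xi^2}{CL}+L^Cb(b+\xi).
\]
Next, $\psi_{J_1}\le\psi':=(\|\alpha_{J_1}\|-\mu_J)^2$. Expanding the square, and using that $\|\alpha_l\|$ is a submartingale, we get $\E\psi'\le\psi_J+D_J$ and $\E|\psi'-\psi_J|\le2(\psi_JD_J)^{1/2}+D_J$. Therefore
\begin{align*}
\E[\psi_{J_1}(1+\phi')]-\psi_J&\le CD_J+C(\psi_JD_J)^{1/2}(Lb+\xi)+\psi_J\E\phi'\\
&\le-\frac{\psi_J\xi^2}{CL}+L^C(D_J+\psi_Jb^2).
\end{align*}
Multiply by $u(I\times J)\Phi_JN_J$ and sum over $\calT$. The left side telescopes to a non-negative number, because $\psi_{J_*}=0$. This proves \eqref{eq:tree}.

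\textbf{Step 4: absorption.} We have $H\le2\underline\alpha^2+2(\|\alpha\|-\underline\alpha)^2+D$. So \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} give
\[
X\les\calM(\Theta)+\Sigma(H(b^2+b\beta)\Theta).
\]
Use $b\beta\le\varepsilon\beta^2+b^2/\varepsilon$. By Lemma \ref{lem:1D}, $\Sigma(H\beta^2\Theta)\les X$. As $X$ is finite, this term can be absorbed with $\varepsilon=L^{-C}$.
\end{proof}

Define
\[
\calC_u(\Theta)=\calM(\Theta)+\Mrow(H(u)\Theta)+\Mcol(H^*(u)\Theta).
\]
By Lemma \ref{lem:1D}, for all $u,v\in\calA$ and all $\Theta$,
\begin{equation}\label{eq:min}
\Sigma(H(u)H^*(v)\Theta)\les\min(\calC_u(\Theta),\calC_v(\Theta)).
\end{equation}

\begin{cor}\label{cor:transfer}
There is $\delta=L^{-C}\le1/(4L)$ with the following property. Let $u,v\in\calA$ and $\Theta=\av u\av v^\theta\Phi$, where $0\le\theta\lesssim1$. Assume that $\Phi$ is a constant times a bounded number of factors $\av{v_i}^{\theta_i}$ with $v_i\in\calA$ and $|\theta_i|\le2\delta$. Then $\calC_u(\Theta)\les\calC_v(\Theta)$. If $\theta=0$, then $\calC_u(\Theta)\les\calM(\Theta)$.
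\end{cor}
\begin{proof}
Apply Proposition \ref{prop:transfer} and its transpose. By \eqref{eq:min}, the terms coming from the $v_i$ are $\les\delta\,\calC_u(\Theta)$ and can be absorbed. The term coming from $v$ is $\les\calC_v(\Theta)$.
\end{proof}

This $\delta$ is fixed from now on.

\begin{lem}\label{lem:sum}
Let $\chi_j$ be non-negative sequences and $g_j\ge0$ functions with $\sum_jg_j\le A$. Suppose that $\chi_j(R)\lesssim g_j$ on at least half of each $R$. Then $\sum_j\chi_j\lesssim A$ and $\sum_j\calC_u(\chi_j\Theta)\lesssim A\,\calC_u(\Theta)$.
\end{lem}
\begin{proof}
Applying the $L^2$ bound of $M$ to level sets gives $\calM(\chi_j\Theta)\lesssim\int g_j\sup_R\Theta_R1_R$. Sum over $j$. Then restrict $\Theta$ to single rows, columns or rectangles.
\end{proof}

By (A2), the lemma applies with $A\les1$ to
\begin{equation}\label{eq:cutoff}
\chi_j=\min(2^{-j}\omega,2^j/\omega)^{c\delta},\qquad\omega=\av v/\av{v'},\quad v,v'\in\calA.
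\end{equation}

\section{Proof of Theorem \ref{thm:max}}\label{sec:max}
We begin with a decomposition that is also used for singular integrals. Let $w\in A_p$, $\sigma=w^{1-p'}$ and $f=F\sigma$, so that $\|f\|_{L^p(w)}=\|F\|_{L^p(\sigma)}$. Put $E_j=\{2^{j-1}<|F|\le2^j\}$. By density we may assume that only finitely many $E_j$ have positive measure, and we use only these $j$.

For $1+\delta\le t\le p$, iterating Buckley's theorem bounds the dyadic strong maximal function $M_0$ of $R_0$ on $L^t(\sigma^{1-t})$ by $B=C\delta^{-2}[\sigma]_{A_{p'}}^2\le e^{CL}$. The Rubio de Francia operator $\calR=\sum_{i\ge0}(2B)^{-i}M_0^i$ has norm at most $2$ on all these spaces, and it produces weights in $\calA$. With $\gamma=\sqrt p$ define
\[
V_j=2^j\min(\sigma,\calR(1_{E_j}\sigma)),\qquad G=\big(\sigma^{-1}\calR(|F|^\gamma\sigma)\big)^{1/\gamma},\qquad V=G\sigma.
\]
Then $V_j,V\in\calA$, $|f|1_{E_j}\le V_j$ and $\|V\|_{L^p(w)}\lesssim\|f\|_{L^p(w)}$. Since $1_{E_j}\lesssim2^{-j\gamma}|F|^\gamma$, we also have $V_j\lesssim2^{-c|j-\log_2G|}V$.

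Given weights $u_j\sim V_j$, set
\[
\lambda_j=2^{-j}\av{u_j}/\av\sigma\lesssim1,\qquad\pi_j=\av{u_j}/\av V\lesssim1.
\]
By (A2), Lemma \ref{lem:sum} applies to $\chi_j=\pi_j^{c\delta}$ with $A\les1$.

\begin{lem}\label{lem:own}
We have $\sum_j\calC_{u_j}\big(2^{j(p-1)}\av{u_j}\lambda_j^{2\delta}\pi_j^{-\delta}\big)\les[\sigma]_{A_\infty}\|f\|_{L^p(w)}^p$.
\end{lem}
\begin{proof}
By Corollary \ref{cor:transfer} we may replace $\calC_{u_j}$ by $\calM$. The sequence equals
\[
2^{jp}\av\sigma\lambda_j^{1+\delta}(2^{-j}\av G^\sigma)^\delta\lesssim2^{jp}\av\sigma\Big(\lambda_j^{1+\delta}+\big(2^{-j}\av{G1_{\{G>2^j\}}}^\sigma\big)^{1+\delta}\Big),
\]
as one sees by considering whether $\av G^\sigma\le2^{j+1}$. By Theorem \ref{thm:emb} and the bound for $\calR$, the sum is
\[
\les[\sigma]_{A_\infty}\sum_j2^{jp}\Big(\sigma(E_j)+\int_{\{G>2^j\}}(2^{-j}G)^{1+\delta}\sigma\Big)\lesssim[\sigma]_{A_\infty}\|F\|_{L^p(\sigma)}^p.\qedhere
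\]
\end{proof}

\begin{lem}\label{lem:cover}
Let $u,\sigma\in\calA$, $t>0$ and $\Theta=\av\sigma^{-2\delta}$. There are numbers $c_R\ge0$, vanishing unless $\av u_R>t/2$, such that $\sum_Rc_R1_R\ge1$ on $\{M_\calD u>t\}$ and
\[
\Sigma(c\Theta)\lesssim W:=\calC_u(\Theta1_{\{\av u>t/2\}}).
\]
\end{lem}
\begin{proof}
We may assume $W>0$. Call $R$ \emph{$\theta$-rich} if $\av u_R>\theta t$. Let $X(\theta)$ be the least value of $\Sigma(c\Theta)$ among such fractional covers that use only $\theta$-rich rectangles. Then $X(\theta)\le X(1)<\infty$ for $\theta\le1$. We claim that for $1/2\le\theta-\eta<\theta\le1$ and $0<\kappa\le\eta/4$,
\begin{equation}\label{eq:iter}
X(\theta-\eta)\lesssim W/\kappa+e^{-\eta^2/(16\kappa)}X(\theta).
\end{equation}
Below, rich means $(\theta-\eta)$-rich and $\beta=\beta(u)$. Take an optimal cover $c$ for $X(\theta)$. For $x\in R=I\times J$ with $c_R>0$, follow the rectangles $I\times J'$ with $x_2\in J'\subset J$ downwards until one is not rich. There are three cases.

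\textbf{Case 1.} They are all rich. Such $x$ are covered by the maximal rich rectangles in the bottom columns. These are disjoint, so they cost at most $W$.

\textbf{Case 2.} The sum of $\beta^2$ over the rich rectangles passed exceeds $\kappa$. Put $y_P=\kappa^{-1}\beta_P^2$ for rich $P$, and $y_P=0$ otherwise. In each column, and for each $i\in\Z$, give the weight $2^{i+1}$ to the maximal $P$ with $y_P>2^i$. This covers all $x$ of Case 2. By (A2), $\Theta_P\sim\sigma^{-2\delta}$ on most of $P$. Integrating over these parts and summing the geometric series in $i$, we see that the cost is $\lesssim\Mcol(y\Theta)\lesssim W/\kappa$.

\textbf{Case 3.} We reach a non-rich $I\times J'$ while the sum is at most $\kappa$. Put $\zeta=\eta/(4\kappa)\ge1$. As long as $\beta\le1/2$, Hoeffding's lemma shows that $\av u^{-\zeta}\exp(-2\zeta^2\sum\beta^2)$ is a Lebesgue supermartingale along the row. Hence these $J'$ fill at most the proportion $(1-\eta)^\zeta e^{2\zeta^2\kappa}\le e^{-\eta^2/(8\kappa)}$ of $J$. Give the weight $c_R$ to each $I\times J'^{(1)}$, which is rich. By (A3) and Cauchy--Schwarz, the cost is
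\[
\lesssim c_R\int_{I\times\bigcup J'}\sigma^{-2\delta}\lesssim e^{-\eta^2/(16\kappa)}c_R\Theta_R|R|.
\]

A point that is in Case 3 for every $R$ inherits its total weight from $c$. So we have built a cover, and \eqref{eq:iter} follows.

Let $Y=e+X/W$ and choose $\kappa=\eta^2/(16\log Y(\theta))$. Then $Y(\theta-\eta)\lesssim\eta^{-2}Y(\theta)^{1/2}$. The numbers $Y_i=Y(1-2^{-i})$ are bounded and satisfy $Y_i\le C4^iY_{i+1}^{1/2}$. Therefore $Y_1\le\prod_{i\ge1}(C4^i)^{2^{1-i}}\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
By the one-third trick it suffices to treat $M_\calD$. Take $k=1$ and $u_j=V_j$. If $\av{V_j}_R>t/2$, then $t\lesssim2^j\av\sigma_R$, and so
\[
t^p\av w_R\le[w]_{A_p}\,t\,(t/\av\sigma_R)^{p-1}\lesssim[w]_{A_p}2^{j(p-1)}\,t\,(2^{-j}t/\av\sigma_R)^{2\delta}.
\]
Lemma \ref{lem:cover} now yields
\[
t^pw(\{M_\calD V_j>t\})\lesssim[w]_{A_p}\,\calC_{V_j}\Big(2^{j(p-1)}\av{V_j}\lambda_j^{2\delta}\min\Big(\frac t{\av{V_j}},\frac{\av{V_j}}t\Big)^\delta\Big).
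\]
Sum over $t\in2^\Z$ by Lemma \ref{lem:sum}, and over $j$ by Lemma \ref{lem:own}. This gives
\[
\sum_j\|M_\calD V_j\|_{L^p(w)}^p\les[w]_{A_p}[\sigma]_{A_\infty}\|f\|_{L^p(w)}^p.
\]
Finally, $\av{|f|}\le\sum_j\pi_j^\delta\av{V_j}^{1-\delta}\av V^\delta$, so $M_\calD f\les(\sup_jM_\calD V_j)^{1-\delta}(M_\calD V)^\delta$. Since $B^\delta\lesssim1$, H\"older's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
\begin{prop}\label{prop:dom}
Let $\Lambda$ be a model form with all $k_i,l_i<k$. If $u_1,u_2,u_3\in\calA$ and $P=\av{u_1}\av{u_2}\av{u_3}$, then
\[
|\Lambda(u_1,u_2,u_3)|\les\calM(P)+\sum_{i\ne j}\Sigma(H(u_i)H^*(u_j)P).
\]
\end{prop}
\begin{proof}
By Proposition \ref{prop:transfer}, the right side controls $\Mrow(H(u_i)P)$ and $\Sigma(D(u_i)P)$ for every $i$, and also their transposes. By Lemma \ref{lem:1D} it then controls $\Sigma(H(u_i)H^*(u_i)P)$.

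\textbf{Shifts and full paraproducts.} Put
\[
t_i=\frac1{u_i(R)}\sum_{I_i,J_i}|I_i\times J_i|^{1/2}|\av{u_i,\tilde h_{I_i}\otimes\tilde h_{J_i}}|\le1.
\]
The part of a shift belonging to $R$ is at most $t_1t_2t_3P_R|R|$. If $\tilde h_{I_i}$ is cancellative, then $t_i\le\E\|\alpha_k\|\le H_R(u_i)^{1/2}$. Symmetrically, $t_i\le H_R^*(u_i)^{1/2}$ if $\tilde h_{J_i}$ is cancellative. If both are, then $t_i$ is at most the Lebesgue mean of $\|\alpha_k\av{u_i}_{I\times J_k}/\av{u_i}_R-\alpha_0\|$. So by \eqref{eq:conv},
\[
t_i\le\E\|\alpha_k-\alpha_0\|+\|\alpha_R\|\|\alpha_R^*\|\lesssim(kD_R(u_i))^{1/2}+(H_R(u_i)H_R^*(u_i))^{1/2}.
\]
Some slot of a shift is cancellative in both variables. The other two cancellations lie in one further slot or in two. In both cases
\[
t_1t_2t_3\lesssim S_R:=k\sum_iD_R(u_i)+\sum_{i,j}H_R(u_i)H_R^*(u_j),
\]
and $\Sigma(SP)$ is acceptable. In the same way, the part of a full paraproduct belonging to $R$ is $\lesssim|a_R|(S_R|R|)^{1/2}P_R$. Here we use in addition that $\sum_R|a_R|^2P_R\le\calM(P)$.

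\textbf{Partial paraproducts.} Fix $I$, drop it from the averages, and number the slots so that $\tilde h_{I_1}$ and $\tilde h_{I_2}$ are cancellative. View $g_i(x_2)=|I_i|^{-1/2}\av{u_i(\cdot,x_2),\tilde h_{I_i}}$ as taking values in $L^\rho$ over the cubes $I_i$. Then $\|\av{g_i}_J\|\lesssim\av{u_i}_J$. For $i=1,2$ we even have $\|\av{g_i}_J\|\lesssim\av{u_i}_J\|\alpha_J(u_i)\|$.

For a tree $\calT$ with top $J_\calT$, let $g^\calT$ be the martingale of $g$ on $J_\calT$ stopped on leaving $\calT$. Put
\[
N_\calT g=\sup_{J\in\calT}|\av g_J|1_J+\Big(\sum_{J\in\calT}|\av{g,h_J}|^2\frac{1_J}{|J|}\Big)^{1/2}.
\]
The vector-valued maximal and square function inequalities in $L^2(L^\rho)$ have constants $\lesssim(\rho')^C$. Hence $\|N_\calT g\|_{L^2(L^\rho)}\les\|g^\calT\|_{L^2(L^\rho)}$.

Split the row into trees from the top down. Start a new tree at $J$ if some $\av{u_i}_J$ differs from $\av{u_i}_{J_\calT}$ by a factor greater than $2$. Also start one if adding $J$ would make $\|N_\calT g_3\|$ exceed $L^C\av{u_3}_{J_\calT}$ on $J$. By Chebyshev's inequality, the new tops of the first kind have total measure $\lesssim\sum_i\sum_{J\in\calT}\beta_J(u_i)^2|J|$. Those of the second kind have total measure at most $|J_\calT|/2$, if $C$ is large. By Lemma \ref{lem:1D}, the tops are thus $L^C$-Carleson. So is the union of the sets $\partial\calT$, where $\partial\calT$ consists of the cubes of $\calT$ that are minimal in the row or have a child outside $\calT$.

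Apply $H^1$--BMO duality for each triple $(I_1,I_2,I_3)$ and then average over the triples. The contribution of $\calT$ is at most a constant times
\begin{align*}
|I|\int\prod_{i=1}^3\|N_\calT g_i\|&\les|I|\av{u_3}_{J_\calT}\|g_1^\calT\|_{L^2(L^\rho)}\|g_2^\calT\|_{L^2(L^\rho)}\\
&\lesssim\sum_{i=1,2}\sum_{J\in\partial\calT}H_{I\times J}(u_i)P_{I\times J}|I\times J|.
\end{align*}
The sum over all trees and rows is $\les\sum_i\Mrow(H(u_i)P)$.
\end{proof}

\subsection*{The case $r=1$}
Let $|f_3|\le w=w_1^{1/p}w_2^{1/q}$ and $\sigma_1=w_1^{1-p'}$, $\sigma_2=w_2^{1-q'}$. We show that
\begin{equation}\label{eq:r1}
|\Lambda(f_1,f_2,f_3)|\les([w_1]_{A_p}[\sigma_1]_{A_\infty})^{1/p}([w_2]_{A_q}[\sigma_2]_{A_\infty})^{1/q}\|f_1\|_{L^p(w_1)}\|f_2\|_{L^q(w_2)}.
\end{equation}
Powers of $k$ are summable against the coefficients of the representation, so this proves Theorem \ref{thm:main} for $r=1$.

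Decompose $f_1$ and $f_2$ as in Section \ref{sec:max}, with majorants $V_i^1$ and $V_j^2$. On $\{2^l<w_1/w_2\le2^{l+1}\}$ the function $f_3$ is dominated by a constant times
\[
V_l^3=\min(2^{-l/q}w_1,2^{l/p}w_2)\in\calA,
\]
and we may assume that only finitely many $l$ occur. A real function dominated by a weight $V$ is the difference of the weights $f+2V$ and $2V$. By linearity it therefore suffices to bound
\[
\sum_{i,j,l}|\Lambda(u_i^1,u_j^2,u_l^3)|,\qquad u_i^1\sim V_i^1,\quad u_j^2\sim V_j^2,\quad u_l^3\sim V_l^3.
\]

Fix $(i,j,l)$ and denote the three weights by $u_1,u_2,u_3$. Let $\omega_l=2^{-l}\av{w_1}/\av{w_2}$ and $\varphi=(\omega_l\pi_j^2/\pi_i^1)^\delta$, where the superscripts of $\pi$ indicate the slot. Then $P=\Theta_1^{1/p}\Theta_2^{1/q}$ with
\[
\Theta_1=2^{l/q}\av{u_3}\av{u_1}^p\varphi^{1/q},\qquad\Theta_2=2^{-l/p}\av{u_3}\av{u_2}^q\varphi^{-1/p}.
\]
Corollary \ref{cor:transfer} gives $\calC_{u_3}(\Theta_1)\les\calC_{u_1}(\Theta_1)$. Any two distinct slots include slot $1$ or slot $3$. So by \eqref{eq:min},
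\[
\Sigma(H(u_a)H^*(u_b)\Theta_1)\les\calC_{u_1}(\Theta_1),\qquad a\ne b.
\]
The same holds for $\Theta_2$ and $u_2$. By Proposition \ref{prop:dom} and H\"older's inequality,
\begin{equation}\label{eq:holder}
\sum_{i,j,l}|\Lambda(u_1,u_2,u_3)|\les\Big(\sum_{i,j,l}\calC_{u_1}(\Theta_1)\Big)^{1/p}\Big(\sum_{i,j,l}\calC_{u_2}(\Theta_2)\Big)^{1/q}.
\end{equation}
Now $2^{l/q}\av{u_3}\lesssim\av{w_1}\min(1,1/\omega_l)$ and $\av{w_1}\le[w_1]_{A_p}\av{\sigma_1}^{1-p}$. Hence
\[
\Theta_1\lesssim[w_1]_{A_p}\,2^{i(p-1)}\av{u_1}(\lambda_i^1)^{2\delta}(\pi_i^1)^{-\delta}\cdot(\pi_j^2)^{\delta/q}\min(\omega_l,1/\omega_l)^{\delta/q}.
\]
Sum over $j$ and $l$ by Lemma \ref{lem:sum} and \eqref{eq:cutoff}, and over $i$ by Lemma \ref{lem:own}. The first sum on the right of \eqref{eq:holder} is $\les[w_1]_{A_p}[\sigma_1]_{A_\infty}\|f_1\|_{L^p(w_1)}^p$. The second is symmetric, and \eqref{eq:r1} follows.

\subsection*{The case $r\ne1$}
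We extrapolate as in \cite{Du}. Let $p_0=p/r$ and $q_0=q/r$, and normalise $\|f\|_{L^p(w_1)}=\|g\|_{L^q(w_2)}=1$. We define $U_1$ and $W_1$; the weights $U_2$ and $W_2$ are defined in the same way. Put $W=W_1^{1/p_0}W_2^{1/q_0}$.

Suppose $r<1$. Theorem \ref{thm:max} and the Rubio de Francia algorithm give $U_1\ge|f|$ with $\|U_1\|_{L^p(w_1)}\le2$ and $[U_1]_{A_1}\les[w_1]_{A_p}^{1/(p-1)}$. For $W_1=w_1U_1^{p-p_0}$ we have $\|f\|_{L^{p_0}(W_1)}\lesssim1$ and
\[
[W_1]_{A_{p_0}}\le[w_1]_{A_p}[U_1]_{A_1}^{p_0-p}\les[w_1]_{A_p}^{(p_0-1)/(p-1)}.
\]
Since $W=w(U_1U_2)^{r-1}$, H\"older's inequality gives
\[
\|T(f,g)\|_{L^r(w)}\le\|T(f,g)\|_{L^1(W)}\|U_1U_2\|_{L^r(w)}^{1-r}.
\]
The case $r=1$ finishes the proof.

Suppose $r>1$, and let $h\ge0$ have norm one in $L^{r'}(w)$. The algorithm in $L^{p'}(\sigma_1)$ gives $U_1$ of norm at most $2$ with $U_1^{p'}\sigma_1\ge h^{r'}w$ and $[U_1]_{A_1}\les[w_1]_{A_p}$. Put $W_1=U_1^\theta w_1^{1-\theta}$, where $\theta=p'/r'<1$. Then $W\ge hw$, $\|f\|_{L^{p_0}(W_1)}\lesssim1$ and $[W_1]_{A_{p_0}}\le[U_1]_{A_1}^\theta[w_1]_{A_p}^{1-\theta}\les[w_1]_{A_p}$. The case $r=1$ gives the exponent $1/(p_0-1)=r/(p-r)$. \qed

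\subsection*{The upper bound in Theorem \ref{thm:lin}}
Decompose $f_1\in L^p(w)$ and $f_3\in L^{p'}(\sigma)$ into pieces $u_1$ and $u_3$ as above, and take $u_2=1$, so that $H(u_2)=H^*(u_2)=0$. With $\varphi=(\pi_j^3/\pi_i^1)^\delta$ we have $P\le[w]_{A_p}^{1/p}\Theta_1^{1/p}\Theta_3^{1/p'}$, where
\[
\Theta_1=\av{u_1}^p\av\sigma^{1-p}\varphi^{1/p'},\qquad\Theta_3=\av{u_3}^{p'}\av w^{1-p'}\varphi^{-1/p}.
\]
Proposition \ref{prop:dom}, \eqref{eq:min} and Lemmas \ref{lem:sum} and \ref{lem:own} bound the norm of the form by
\[
L^C[w]_{A_p}^{1/p}[\sigma]_{A_\infty}^{1/p}[w]_{A_\infty}^{1/p'}\les[w]_{A_p}^{1+\frac1{p(p-1)}}.
\]

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}
\subsection*{Parts (1) and (2)}
Let $T=T_n\otimes T_m$, where $T_d$ is the sum of bilinear Riesz transforms on $\R^d$ with kernel
\[
\frac{(2x-y-z)\cdot(1,\dots,1)}{(|x-y|^2+|x-z|^2)^{d+1/2}}.
\]
This kernel is $\sim(|x|+|y|+|z|)^{-2d}$ when $x$ lies in the positive orthant and $y,z$ in the negative one.

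For (1) we use power weights, as in \cite{LMS}. By symmetry let $0<\varepsilon_1\le\varepsilon_2\le1$. Take $w_1=|x_1|^{n(1-\varepsilon_1)(p-1)}$ and $w_2=|x_1|^{n(1-\varepsilon_2)(q-1)}$. Then $[w_1]_{A_p}\sim\varepsilon_1^{1-p}$ and $[w_2]_{A_q}\sim\varepsilon_2^{1-q}$. Let
\[
f=|x_1|^{n(\varepsilon_1-1)},\qquad g=|x_1|^{n(\varepsilon_2/q'+\varepsilon_1/q-1)}
\]
on $[-1,0]^{n+m}$, and zero elsewhere. On this cube $f^pw_1=g^qw_2=(fg)^rw$ and $T(f,g)(-x)\gtrsim(\varepsilon_1\varepsilon_2)^{-1}f(x)g(x)$. Hence $\|T\|\gtrsim(\varepsilon_1\varepsilon_2)^{-1}$.

For (2), Lerner \cite[Section 2]{Le} constructs weights $w$ on $\R^2$, even in each variable, and functions $f\ge0$ supported in a small square $[0,a]^2$, such that
\[
\Big(\int f\Big)^2\int_{[a,1]^2}\frac{w(x)}{(x_1x_2)^2}\,dx\gtrsim[w]_{A_2}^2\log[w]_{A_2}\|f\|_{L^2(w)}^2.
\]
On $[a,1]^2$ we have $|T(f,f)(-x)|\gtrsim(\int f)^2(x_1x_2)^{-2}$, and (2) follows.

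\subsection*{Part (3)}
Let $Q$ and $\nu$ be large integers with $\nu^2\sim Q^{\min(p,q)-1}$. We combine low-discrepancy point sets, which also underlie \cite{BCOR}, with the classical device of iterating a construction at widely separated scales.

\textbf{Step 1: one generation.} All objects in this step are $\Z^2$-periodic. Let $\Gamma$ be the Hammersley set, which has exactly one point in each dyadic rectangle of area $2^{-\nu}$ in the unit square. A \emph{box} at $z\in\Gamma$ is a rectangle centred at $z$ whose sides are powers of two in $[2^{-\nu},1]$. The smallest boxes $S_z$ are disjoint. Let $P_z=z+P_0$ be the boxes of one shape, let $R$ be any rectangle, and put $R^+=R+P_0$. Then
\begin{equation}\label{eq:count}
\Big\langle\sum_z\frac{1_{P_z}}{|P_z|}\Big\rangle_R\lesssim\frac{\#(\Gamma\cap R^+)}{|R^+|}\lesssim2^\nu+\frac{1_{\{\Gamma\cap R^+\ne\emptyset\}}}{|R^+|}.
\end{equation}
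Fix constants $1\ll B\ll A$ and a number $a\sim2^{-\nu}/(A\nu)$, all powers of two. Let $Z$ be the union of the boxes of area $a$. It has density $O(1/A)$ on every horizontal and vertical line. Define
\[
\phi=1+a\sum_z\Big(\frac{1_{S_z}}{|S_z|}+\nu^{-2}\sum_{P\text{ box at }z,\ |P|\le a}\frac{1_P}{|P|}\Big).
\]
If $R^+$ contains $z$ and $|R^+|\ll a$, then $R$ lies in a box at $z$ of area $\sim|R^+|$. So \eqref{eq:count} gives
\begin{equation}\label{eq:flower}
\av\phi_R\lesssim\nu^2\inf_R\phi\quad\text{for all }R,\qquad\av\phi_R\lesssim1\quad\text{unless }R\subset Z.
\end{equation}
Mollifying at a tiny scale and enlarging $Z$ slightly, we may assume that $\phi$ is continuous and equals $1$ off $Z$.

Call a box of area $Ba$ with both sides at least $2^{1-\nu}$ a \emph{petal}. There are $\sim\nu$ petals at each $z$. By \eqref{eq:count}, every petal $P$ satisfies
\[
\sum_{P'\text{ petal}}|P\cap P'|\lesssim|P|,\qquad|P\cap Z|\lesssim(B^{-1}\log B+A^{-1})|P|.
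\]

Choose a continuous $0\le\zeta\le1$ that equals $1$ on $Z$ and on a family of very thin, equally spaced diagonal stripes of density $1/10$. Let it vanish exactly outside a tiny polygonal neighbourhood of these sets. Then $\{0<\zeta<1\}$ has density at most $1/Q$, and the mean of $\zeta$ on every horizontal and vertical line is $1/10+O(1/A)$. Let
\[
\Pi h(x)=\int_0^1h(x_1,t)\,dt+\int_0^1h(t,x_2)\,dt-\int_{[0,1]^2}h.
\]
The map $g\mapsto1+\Pi(\zeta g)$ is a contraction in the supremum norm. Its fixed point is $g=10/9+O(1/A)\in[1,2]$. Since $\Pi$ preserves line means, $\chi=(1-\zeta)g$ has mean exactly $1$ on every horizontal and vertical line.

\textbf{Step 2: the weights.} For $t\in\{p,q\}$ and integers $1=N_1\ll\dots\ll N_Q$, put $\sigma^{(Q+1)}=1$ and
\[
\sigma^{(j)}(x)=(\zeta\phi^{1-t'})(N_jx)+\chi(N_jx)\sigma^{(j+1)}(x).
\]
Then $\sigma=\sigma^{(1)}$ is a fixed positive continuous function of $(N_1x,\dots,N_Qx)$ on a torus. So if the ratios $N_{j+1}/N_j$ are large enough, we may freeze slow variables and average out fast ones with negligible error.

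On a horizontal or vertical segment much longer than $1/N_j$, the mean of $\sigma^{(j)}$ is $\sim Q+2-j$. By convexity and $g\ge1$,
\[
(\sigma^{(j)})^{1-t}\le(\zeta\phi)(N_jx)+(1-\zeta(N_jx))(\sigma^{(j+1)})^{1-t}.
\]
By downward induction, the mean of $(\sigma^{(j)})^{1-t}$ on such a segment is $\lesssim1$.

Given a rectangle $R$ with longer side $\ell$, choose $j$ with $N_{j-1}\ell\ll1\ll N_{j+1}\ell$, where $N_0=0$ and $N_{Q+1}=\infty$. On $R$ we have $\sigma\sim c_0+c_1\sigma^{(j)}$ with constants $c_0,c_1\ge0$. It is thus enough to bound $\av{\sigma^{(j)}}_R^{t-1}\av{(\sigma^{(j)})^{1-t}}_R$. If $N_jR\subset Z$, this is $\lesssim\nu^2$ by \eqref{eq:flower}. Otherwise the two averages are $\lesssim Q$ and $\lesssim1$. Hence $[\sigma^{1-t}]_{A_t}\lesssim Q^{t-1}$. The choices $t=p$ and $t=q$ define $\sigma_1,\sigma_2$ and $w_1,w_2$.

\textbf{Step 3: the operator.} Let
\[
\rho_j(x)=\prod_{l<j}\chi(N_lx),\qquad\Omega_j=\{x\in[0,1]^2\colon\zeta(N_lx)=0\text{ for all }l<j\}.
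\]
Then $\int_{\Omega_j}\rho_j\gtrsim(1-2/Q)^j\gtrsim1$. For $j\le Q/2$, consider the $z\in\Gamma$ with $N_j^{-1}(z+[-1,1]^2)\subset\Omega_j$. Let $\mathcal F_{j,z}$ consist of the rectangles $N_j^{-1}P$, where $P$ is a petal at $z$.

On a fixed proportion of each petal, $\zeta=1$ and boundedly many petals overlap. Later generations live where $\zeta=0$. So the rectangles of all the $\mathcal F_{j,z}$ satisfy $\sum_{R\subset\Omega}|R|\lesssim|\Omega|$ for open sets $\Omega$.

Let $\varphi_R\ge0$ and $\psi_R$ be smooth tensor product bumps adapted to $R$ and supported there. We require $\int\varphi_R=1$, and that $\psi_R$ has mean zero in each variable and equals $1$ on $\frac12R$. For signs $\epsilon_{j,z}$ put
\[
T(f_1,f_2)=\sum_{j,z}\epsilon_{j,z}\sum_{R\in\mathcal F_{j,z}}\av{f_1,\varphi_R}\av{f_2,\varphi_R}\psi_R.
\]
This is a smooth paraproduct with product Carleson coefficients, and hence a CZO with constants $\lesssim1$. Indeed, the full kernel estimates hold because each point lies in boundedly many rectangles of each shape. The partial kernel estimates hold because fixing the scale and position in one variable leaves a bounded one-parameter paraproduct. Further, $T(1,1)$ lies in product BMO, all adjoints and partial adjoints vanish on $(1,1)$, and the remaining testing conditions follow from the boundedness of $T$.

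Take $f_i=\sigma_i1_{[0,1]^2}$. Then $\|f_1\|_{L^p(w_1)}^r\|f_2\|_{L^q(w_2)}^r\lesssim Q$. For $R\in\mathcal F_{j,z}$ we have $\av{f_i,\varphi_R}\gtrsim Q\rho_j$, because $Z$ occupies only a small part of a petal. The squares $N_j^{-1}S_z$ are disjoint. On such a square $w=\rho_j^{1-2r}\phi(N_jx)$, and the inner sum belonging to $(j,z)$ is $\gtrsim\nu Q^2\rho_j^2$. The integral of $\phi$ over the squares $S_z$ of one period is $\gtrsim1/\nu$. Averaging over the signs and using Jensen's inequality, we obtain
\[
\E_\epsilon\|T(f_1,f_2)\|_{L^r(w)}^r\gtrsim\sum_{j\le Q/2}\nu^{r-1}Q^{2r}\int_{\Omega_j}\rho_j\gtrsim\nu^{r-1}Q^{2r+1}.
\]
So $\|T\|\gtrsim Q^2\nu^{1/r'}$ for some choice of signs, which proves (3). \qed

\subsection*{The lower bound in Theorem \ref{thm:lin}}
Use the same construction with $t=2$ and $\nu^2\sim Q$, and omit the factor $\av{f_2,\varphi_R}$. For $w=1/\sigma$ and $f=\sigma1_{[0,1]^2}$ we get $[w]_{A_2}\lesssim Q$, $\|f\|_{L^2(w)}^2\lesssim Q$ and $\E_\epsilon\|Tf\|_{L^2(w)}^2\gtrsim\nu Q^3$. For some choice of signs the norm is therefore $\gtrsim Q^{5/4}$. \qed

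\end{document}
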